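\documentclass[oneside,reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title[Nonlinear stability of neutron stars]{Nonlinear stability of neutron stars \\ below the Oppenheimer--Volkoff limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{35Q76, 35Q83, 49J40, 83C05}
\keywords{Einstein--Vlasov system, field of extremals, global existence, neutron stars, nonlinear stability, Oppenheimer--Volkoff limit}

\begin{abstract}
We consider neutron stars in general relativity, modelled by the spherically symmetric Einstein--Vlasov system. We show that, up to the first maximum of the mass along their family, the Oppenheimer--Volkoff stars are strict local minimizers of the mass at fixed particle number, and that all these stars are nonlinearly stable. Small perturbations lead to global, causally geodesically complete solutions which stay close to the star for all times. The results also hold for isotropic polytropes and for the King model.
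\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Degeneracy pressure can support a cold star only if the star is not too heavy. For Newtonian gravity this is the content of the Chandrasekhar theory, in which one minimizes
$$
\int_{\R^3} j_{\rm F}(n(x))\dd x-\frac{\tau}{2}\iint_{\R^3\times\R^3}\frac{n(x)n(y)}{|x-y|}\dd x\dd y
$$
over number densities $n$ of integral one. Here $j_{\rm F}(n)$ is the energy density of an ideal relativistic Fermi gas. Minimizers exist when $\tau$ is below a critical value $\tau_c$ \cite{AuBe-71,LiYa-87}, and Nguyen \cite{Ng-19} proved that they shrink to a point, with the Lane--Emden profile, as $\tau\uparrow\tau_c$. Collapsing fluid solutions slightly above the critical mass were recently constructed by Chen and Lin \cite{ChLi-26}.

A star that shrinks in this way leaves the range of Newtonian gravity, and for neutron stars it is general relativity that sets the maximal mass. In 1939, Oppenheimer and Volkoff \cite{OpVo-39} solved the static Einstein equations for the same Fermi gas. They found that the mass increases with the central density until it reaches about $0.7$ solar masses, and then decreases. The stars before this maximum are regarded as stable on the evidence of linearized equations and numerical simulations. In this paper we prove that they are stable under the nonlinear evolution, in spherical symmetry.

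An ideal gas which interacts only through gravity is governed by the Einstein--Vlasov system. We set the speed of light, the gravitational constant and the particle mass equal to one, and write the metric as
$$
-e^{2\mu(t,r)}{\rm d}t^2+e^{2\lambda(t,r)}{\rm d}r^2+r^2({\rm d}\theta^2+\sin^2\theta\dd\varphi^2).
$$
The phase space density $f(t,x,v)\ge0$ is \emph{spherically symmetric}, that is, invariant under simultaneous rotations of $x,v\in\R^3$. With $r=|x|$, $w=x\cdot v/r$ and $\jv=\sqrt{1+|v|^2}$, the equations are
\begin{gather}
\partial_tf+e^{\mu-\lambda}\frac{v}{\jv}\cdot\nabla_xf-\left(\dot\lambda w+e^{\mu-\lambda}\mu'\jv\right)\frac{x}{r}\cdot\nabla_vf=0,\label{eq:vlasov}\\
e^{-2\lambda}=1-\frac{2m}{r},\qquad \mu'=e^{2\lambda}\left(\frac{m}{r^2}+4\pi rp\right),\qquad \mu(t,\infty)=0,\label{eq:field}\\
\dot\lambda=-4\pi re^{\mu+\lambda}j.\label{eq:lambdadot}
\end{gather}
A dot and a prime stand for $\partial_t$ and $\partial_r$, and
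$$
\rho=\int_{\R^3}\jv f\dd v,\quad j=\int_{\R^3}wf\dd v,\quad p=\int_{\R^3}\frac{w^2}{\jv}f\dd v,\quad m(t,r)=4\pi\int_0^rs^2\rho(t,s)\dd s.
$$
We will use the local theory of Rein and Rendall \cite{ReRe-92}. Every spherically symmetric datum $0\le\mathring f\in C^1_c(\R^6)$ with $2m<r$ for all $r>0$ launches a unique \emph{regular solution} on a maximal interval $[0,T_{\max})$. For such a solution $f$, $\lambda$, $\mu$ and $\mu'$ are $C^1$, the support of $f$ is compact locally uniformly in time, and $f$ is constant along the characteristic flow of \eqref{eq:vlasov}. If $|v|$ is bounded on the support of $f$ over $[0,T_{\max})$, then $T_{\max}=\infty$.

The static stars are built from a profile $\Phi:(-\infty,1]\to[0,\infty)$ such that
\begin{itemize}
\item[($\Phi_1$)] $\Phi$ is non-decreasing and vanishes on $(-\infty,0]$, and
\item[($\Phi_2$)] for some $0\le k<\frac32$, the function $\eta^{-k}\Phi(\eta)$ extends from $(0,1]$ to a positive continuous function on $[0,1]$.
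\end{itemize}
For $y\in\R$ we put
$$
F_y(v)=\Phi(1-e^{-y}\jv),\qquad g(y)=\int_{\R^3}\jv F_y(v)\dd v,\qquad h(y)=\frac13\int_{\R^3}\frac{|v|^2}{\jv}F_y(v)\dd v.
$$
The neutron star corresponds to $\Phi=\bar f\,\mathbf 1_{\{\eta>0\}}$, where $\bar f$ is the largest phase space density allowed by the Pauli principle. Then $F_y$ is the Fermi sea with Fermi energy $e^y$. The polytropes $\Phi=\eta_+^k$ with $0<k<\frac32$ and the King model $\Phi=(e^\eta-1)_+$ are also admissible.

For $\kappa\in\R$, let $(y_\kappa,m_\kappa)$ solve the Tolman--Oppenheimer--Volkoff equations
\begin{equation}\label{eq:TOV}
y'=-\frac{m+4\pi r^3h(y)}{r(r-2m)},\qquad m'=4\pi r^2g(y),\qquad y(0)=\kappa,\quad m(0)=0.
\end{equation}
For $\kappa\le0$ the solution is $(\kappa,0)$. For $\kappa>0$ there is a unique solution on $[0,\infty)$, it satisfies $2m_\kappa<r$, and $y_\kappa$ is strictly decreasing and vanishes at a finite radius $R_\kappa$ (see \cite{RaRe-13}). The functions
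$$
f_\kappa(x,v)=F_{y_\kappa(|x|)}(v),\qquad e^{-2\lambda_\kappa}=1-\frac{2m_\kappa}{r},\qquad \mu_\kappa=y_\kappa(\infty)-y_\kappa
$$
describe a static star with central energy density $g(\kappa)$, radius $R_\kappa$ and mass $M(\kappa)=m_\kappa(R_\kappa)$. The function $M$ is $C^1$ on $(0,\infty)$, and we denote its first critical point by
$$
\kappa_c:=\inf\{\kappa>0:M'(\kappa)\le0\},
$$
with $\inf\emptyset=\infty$. For the Fermi gas, this is the point located numerically in \cite{OpVo-39}, and $M(\kappa_c)$ is the \emph{Oppenheimer--Volkoff limit}.

Distances will be measured in the norm $\|f\|=\iint\jv|f|\dd x\dd v$. The evolution conserves the total mass and a generalized particle number,
$$
\cM(f)=\iint\jv f\dd x\dd v,\qquad \cN(f)=\iint e^{\lambda}G(f)\dd x\dd v,\qquad G(u):=\int_0^1\min\{u,\Phi(\eta)\}\dd\eta,
$$
where $\lambda$ is determined by $f$ through \eqref{eq:field}. For the Fermi gas and $f\le\bar f$ we have $G(f)=f$, so that $\cN(f)$ is the number of neutrons.

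We begin with the variational problem which replaces the Chandrasekhar theory.

\begin{theorem}[Local minimality]\label{thm:min}
Assume $(\Phi_1)$--$(\Phi_2)$. Then $\kappa_c>0$ and the following hold.
\begin{itemize}
\item[(i)] Let $0<\kappa_*<\kappa_c$ and $B>0$. There exist $\varepsilon_0,c>0$ with the following property. If $f\ge0$ is spherically symmetric, $\rho\le B$ and $\|f-f_{\kappa_*}\|\le\varepsilon_0$, then $2m<r$, there is a unique $\kappa_f\in(0,\kappa_c)$ with $M(\kappa_f)=\cM(f)$, and
\begin{equation}\label{ineq:main}
\cN(f_{\kappa_f})-\cN(f)\ge c\,\|f-f_{\kappa_f}\|^2.
\end{equation}
\item[(ii)] If $M'(\kappa_*)<0$, then $f_{\kappa_*}$ is the limit of spherically symmetric densities $f\ge0$, with uniformly bounded $\rho$, such that $\cM(f)=M(\kappa_*)$ and $\cN(f)>\cN(f_{\kappa_*})$.
\end{itemize}
\end{theorem}

Both $M(\kappa)$ and $\cN(f_\kappa)$ increase on $(0,\kappa_c)$. Hence (i) shows that $f_{\kappa_*}$ is a strict local minimizer of the mass at fixed particle number. In contrast to the Newtonian case, the bound on $\rho$ cannot be dropped. As Zel'dovich observed \cite{Ze-62}, an arbitrarily light core in which $2m/r$ is close to $1$ can hold arbitrarily many particles.

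The variational principle and the role of the mass maximum go back to Harrison, Thorne, Wakano and Wheeler \cite{HTWW-65}, and the second variation was analyzed rigorously by Had\v zi\'c and Lin \cite{HaLi-21}. Part (ii) is classical in substance and is included to show that the range in (i) is sharp. The new point is the nonlinear inequality \eqref{ineq:main} on an $L^1$ neighborhood.

Zel'dovich's example also shows that the conservation laws alone cannot give stability, since they allow a small black hole to form at the center. Our main result rules this out.

\begin{theorem}[Global existence and nonlinear stability]\label{thm:stability}
Assume $(\Phi_1)$--$(\Phi_2)$, and let $0<\kappa_*<\kappa_c$ and $K\ge1$. There exist $\delta_0,C>0$ such that the following hold for every spherically symmetric $\mathring f\in C_c^1(\R^6)$ with
$$
0\le\mathring f\le K,\qquad \operatorname{supp}\mathring f\subset\{|x|\le K,\ |v|\le K\},\qquad \delta:=\|\mathring f-f_{\kappa_*}\|\le\delta_0.
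$$
\begin{itemize}
\item[(i)] The regular solution with datum $\mathring f$ exists for all $t\in\R$, and $|v|\le C$ on its support.
\item[(ii)] For all $t\in\R$,
$$
\|f(t)-f_{\kappa_*}\|\le C\delta^{\frac12},\qquad \|\lambda(t)-\lambda_{\kappa_*}\|_{L^\infty}+\|\mu(t)-\mu_{\kappa_*}\|_{L^\infty}\le C\delta^{\frac13}.
$$
\item[(iii)] The spacetime is timelike and null geodesically complete, and every outgoing radial light ray reaches $r=\infty$.
\end{itemize}
\end{theorem}

The constant $K$ is arbitrary. Thus the perturbation need not be small pointwise, its derivatives are unrestricted, and it need not have the mass or the particle number of the star.

Linear stability for the Einstein--Vlasov system has been studied since the work of Ipser and Thorne \cite{IpTh-68,Ip-80}. For sufficiently regular profiles it was proved by Had\v zi\'c and Rein \cite{HaRe-13,HaRe-15} for small $\kappa$, and it follows up to the first maximum of the mass from the work of Had\v zi\'c, Lin and Rein \cite{HaLiRe-21,HaLi-21}. The paper \cite{HaLiRe-21} also proves linear instability for large $\kappa$. A variational approach to the nonlinear problem was proposed in \cite{Wo-01}, but the argument is flawed \cite{AnKu-20}. To our knowledge, neither nonlinear stability nor global existence for all nearby data was known for any non-trivial static solution, even for small $\kappa$; see the discussion in the review \cite{Re-23}. Global existence is known near Minkowski space \cite{ReRe-92,LiTa-20,FaJoSm-21} and for outgoing matter \cite{AnKuRe-08}. For Newtonian gravity nonlinear stability is well understood, with classical \cite{GuRe-07,LeMeRa-12} or special relativistic \cite{HaRe-07,LeMeRa-09} kinetic energy.

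The proof of Theorem \ref{thm:min} uses the method of Weierstrass. The functions $m_\kappa$ form a field of extremals, and this gives an exact formula for the left side of \eqref{ineq:main} as an integral of a non-negative density. The main step towards Theorem \ref{thm:stability} is a bound on the particle momenta which is uniform in time and needs no smallness (Lemma \ref{lem:momentum}). It holds as long as $\int_0^\infty\rho\dd r$ and $\lambda$ stay bounded. The reason is that a very energetic particle with bounded angular momentum crosses the star only once, and one crossing multiplies its energy by a bounded factor. To show this we trade the pointwise matter terms in the geodesic equation for spatial integrals. Such exchanges, by integration by parts or Green's formula, were used in \cite{ReReSc-95,An-07,An-10} for estimates on finite time intervals. Uniform bounds from a single passage through the center were obtained for the relativistic Vlasov--Poisson system in \cite{GlSc-85}.

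Our results concern spherically symmetric collisionless matter. We do not treat the Einstein--Euler system, and we do not claim dynamical instability beyond $\kappa_c$. Simulations \cite{GuStRe-21} indicate that collisionless equilibria can remain stable further along their family.

\medskip

Section \ref{sec:min} contains the proof of Theorem \ref{thm:min}, and Section \ref{sec:stability} that of Theorem \ref{thm:stability}.

\section{Local minimality}\label{sec:min}

Throughout this section $\nu=k+\frac32\in[\frac32,3)$. We first study the problem at a fixed point in space. For $y\in\R$ and a function $u\ge0$ of $v$ with $\int\jv u\dd v<\infty$, we define
$$
n(y)=\int_{\R^3}G(F_y)\dd v,\qquad D(u,y)=e^{-y}\left(h(y)+\int_{\R^3}\jv u\dd v\right)-\int_{\R^3}G(u)\dd v.
$$
Note that $G$ is $1$-Lipschitz and $0\le G(s)\le s$. In particular $n\le g$.

\begin{lemma}[Local equilibria]\label{lem:local}
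The functions $g,h,n$ belong to $C^1(\R)$ and vanish for $y\le0$. They satisfy
\begin{equation}\label{eq:thermo}
h'=g+h,\qquad n=e^{-y}(g+h),\qquad n'=e^{-y}g'.
\end{equation}
Moreover, $g'>0$ on $(0,\infty)$, $g(\infty)=\infty$, and for some $g_0>0$,
\begin{equation}\label{eq:gprime}
g'(y)=(g_0\nu+o(1))\,y^{\nu-1}\qquad\text{as }y\downarrow0.
\end{equation}
Finally, $D(u,y)\ge0$, and for all $0<\theta\le\frac12$,
\begin{equation}\label{ineq:local}
\int_{\R^3}\jv|u-F_y|\dd v\le\frac{e^y}{\theta}D(u,y)+g(y+2\theta)-g(y-2\theta).
\end{equation}
\end{lemma}

\begin{proof}
For $y>0$, the substitution $\jv=e^ys$ gives
\begin{align*}
g(y)&=4\pi e^{4y}\int_{e^{-y}}^1\Phi(1-s)\,s^2(s^2-e^{-2y})^{\frac12}\dd s,\\
h(y)&=\frac{4\pi}{3}e^{4y}\int_{e^{-y}}^1\Phi(1-s)(s^2-e^{-2y})^{\frac32}\dd s.
\end{align*}
Differentiating, we find $h'=g+h$ and
$$
g'(y)=4g(y)+4\pi e^{2y}\int_{e^{-y}}^1\Phi(1-s)\,s^2(s^2-e^{-2y})^{-\frac12}\dd s.
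$$
By $(\Phi_2)$, the last integral is positive and continuous, and it is asymptotic to a positive multiple of $y^{k+\frac12}$ as $y\downarrow0$. This proves the assertions on $g$ and $h$.

For numbers $u\ge0$ and $s>0$, the definition of $G$ gives
\begin{align}
d(u,s)&:=\int_{-\infty}^{1-s}\Phi(\eta)\dd\eta+su-G(u)\nonumber\\
&\phantom{:}=\int_{-\infty}^{1-s}(\Phi(\eta)-u)_+\dd\eta+\int_{1-s}^1(u-\Phi(\eta))_+\dd\eta.\label{eq:d}
\end{align}
Thus $d\ge0$ and $d(\Phi(1-s),s)=0$. We take $s=e^{-y}\jv$. The integral over $v$ of $\int_{-\infty}^{1-s}\Phi$ equals $e^{-y}h(y)$, because both expressions vanish for $y\le0$ and have derivative $e^{-y}g(y)$. Therefore
$$
D(u,y)=\int_{\R^3}d(u(v),e^{-y}\jv)\dd v\ge0,\qquad D(F_y,y)=0.
$$
The last equality is the second identity in \eqref{eq:thermo}, and the third follows by differentiation.

Put $\Phi_\pm=\Phi(1-(1\mp\theta)s)$. Restricting the integrals in \eqref{eq:d} to $|\eta-(1-s)|\le\theta s$ and using $(\Phi_1)$, we obtain $d(u,s)\ge\theta s\,[(\Phi_--u)_++(u-\Phi_+)_+]$. Since $\Phi_-\le\Phi(1-s)\le\Phi_+$, it follows that
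$$
|u-\Phi(1-s)|\le\frac{d(u,s)}{\theta s}+\Phi_+-\Phi_-.
$$
For $s=e^{-y}\jv$ we have $F_{y-2\theta}\le\Phi_-\le\Phi_+\le F_{y+2\theta}$. Multiplication by $\jv$ and integration give \eqref{ineq:local}.
\end{proof}

Next we vary the central value $\kappa$. Near $r=0$, the system \eqref{eq:TOV} is a contractive fixed point problem for $y$, in which $m(r)/r^3=4\pi\int_0^1s^2g(y(rs))\dd s$. Away from $r=0$ it is a regular ordinary differential equation. Since $g,h\in C^1(\R)$, the map $\kappa\mapsto(y_\kappa,m_\kappa/r^3)$ is $C^1$ from $\R$ to $C([0,R])^2$ for every $R$. The derivatives $Y_\kappa=\partial_\kappa y_\kappa$ and $Z_\kappa=\partial_\kappa m_\kappa$ solve
\begin{equation}\label{eq:jacobi}
Z'=4\pi r^2g'(y)Y,\qquad Y'=-e^{4\lambda}\frac{1+8\pi r^2h(y)}{r^2}Z-4\pi re^{2\lambda}(g+h)(y)\,Y,
\end{equation}
with $Y(0)=1$ and $Z(0)=0$. For $\kappa>0$, the radius $R_\kappa$ is continuous because $y_\kappa'<0$. Hence $M$ is $C^1$, and $Z_\kappa(r)=M'(\kappa)$ for $r\ge R_\kappa$.

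\begin{lemma}[No conjugate points]\label{lem:conjugate}
We have $\kappa_c>0$, and $Z_\kappa(r)>0$ for all $0<\kappa<\kappa_c$ and $r>0$.
\end{lemma}

\begin{proof}
Let $I$ be the set of $\kappa>0$ for which $Z_\kappa>0$ on $(0,\infty)$. The function $Z_\kappa(r)/r^3$ is jointly continuous and equals $\frac{4\pi}{3}g'(\kappa)>0$ at $r=0$, while $Z_\kappa$ is constant for $r\ge R_\kappa$. Hence $I$ is open.

Let $\kappa\in(0,\kappa_c)$ be a limit point of $I$. Then $Z_\kappa\ge0$, and $Z_\kappa=M'(\kappa)>0$ on $[R_\kappa,\infty)$. If $Z_\kappa(r_0)=0$ for some $0<r_0<R_\kappa$, then $Z_\kappa'(r_0)=0$. Since $g'(y_\kappa(r_0))>0$, this gives $Y_\kappa(r_0)=0$. By \eqref{eq:jacobi}, $Y_\kappa$ then vanishes identically, contrary to $Y_\kappa(0)=1$. Thus $I\cap(0,\kappa_c)$ is open and closed in $(0,\kappa_c)$.

It remains to show that $I$ contains all small $\kappa>0$. Write
$$
y_{\alpha\kappa}(r)=\kappa u(\xi),\qquad m_{\alpha\kappa}(r)=\kappa^{\frac{3-\nu}{2}}\fm(\xi),\qquad \xi=\kappa^{\frac{\nu-1}{2}}r.
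$$
Then $u(0)=\alpha$, $\fm(0)=0$ and
$$
u'=-\frac{\fm+4\pi\xi^3\kappa^{-\nu}h(\kappa u)}{\xi(\xi-2\kappa\fm)},\qquad \fm'=4\pi\xi^2\kappa^{-\nu}g(\kappa u).
$$
By \eqref{eq:thermo} and \eqref{eq:gprime}, we have $\kappa^{-\nu}g(\kappa u)\to g_0u_+^\nu$ and $\kappa^{-\nu}h(\kappa u)\to0$ in $C^1_{\rm loc}(\R)$ as $\kappa\downarrow0$. Consequently, at $\alpha=1$, the pair $(u,\fm/\xi^3)$ and its derivative in $\alpha$ converge uniformly on bounded intervals to the same quantities for the Lane--Emden system
$$
u'=-\fm/\xi^2,\qquad \fm'=4\pi g_0\xi^2u_+^\nu.
$$
Since $\nu<5$, the Lane--Emden solution has a zero $\xi_0$ and is negative beyond it. Its mass function for the central value $\alpha$ is $\alpha^{(3-\nu)/2}\fm(\alpha^{(\nu-1)/2}\xi)$, where $\fm$ belongs to $\alpha=1$. Therefore
$$
\partial_\alpha\fm\big|_{\alpha=1}=\frac{3-\nu}{2}\fm+\frac{\nu-1}{2}\xi\fm'\ge c\xi^3\qquad\text{on }[0,\xi_0+1]
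$$
for some $c>0$. For small $\kappa$, it follows that $u(\xi_0+1)<0$ and that $Z_\kappa>0$ for $0<\xi\le\xi_0+1$. As $Z_\kappa$ is constant outside the star, $\kappa\in I$.
\end{proof}

Let $N_\kappa(r)=4\pi\int_0^rs^2e^{\lambda_\kappa}n(y_\kappa)\dd s$, so that $N_\kappa(r)=\cN(f_\kappa)$ for $r\ge R_\kappa$.

\begin{lemma}[Variation of the particle number]\label{lem:first}
For all $\kappa>0$ and $r\ge0$,
\begin{equation}\label{eq:first}
\partial_\kappa N_\kappa(r)=e^{\lambda_\kappa(r)-y_\kappa(r)}Z_\kappa(r).
\end{equation}
\end{lemma}

\begin{proof}
Both sides vanish at $r=0$. By \eqref{eq:TOV} we have $\lambda'-y'=4\pi re^{2\lambda}(g+h)$, and hence
\begin{equation}\label{eq:EL}
(e^{\lambda-y})'=4\pi re^{3\lambda}n(y).
\end{equation}
Also $\partial_\kappa e^\lambda=e^{3\lambda}Z/r$. Using \eqref{eq:thermo} and \eqref{eq:jacobi}, we see that the derivative in $r$ of each side of \eqref{eq:first} is $4\pi re^{3\lambda}n(y)Z+4\pi r^2e^{\lambda-y}g'(y)Y$.
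\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:min} (i)]
The constants $c,C>0$ below depend only on $\Phi$, $\kappa_*$ and $B$.

\emph{The field of extremals.} Fix $0<\kappa_-<\kappa_*<\kappa_+<\kappa_c$ and $\kappa_1>\kappa_+$ with $g(\kappa_1/2)\ge B$. Choose $r_1\in(0,1)$ such that $\frac12\le Y_\kappa(r)\le2$ for $0\le r\le r_1$ and $0\le\kappa\le\kappa_1$. Since $y_0\equiv0$, on this set we have $\kappa/2\le y_\kappa(r)\le\kappa$. In particular,
\begin{equation}\label{ineq:cover}
m_{\kappa_1}(r)\ge\frac{4\pi}{3}Br^3\qquad\text{for }r\le r_1.
\end{equation}
Let $R_0=1+\max\{R_\kappa:\kappa_-\le\kappa\le\kappa_+\}$ and
$$
\mathcal D=\big((0,r_1]\times(0,\kappa_1]\big)\cup\big([r_1,\infty)\times[\kappa_-,\kappa_+]\big).
$$
For $(r,\kappa)\in\mathcal D$ we have
\begin{equation}\label{ineq:field}
Z_\kappa(r)\ge c\,g'(\kappa)\min\{r,1\}^3,\qquad |\partial_\kappa g(y_\kappa(r))|\le Cg'(\kappa)\mathbf 1_{\{r\le R_0\}},\qquad e^{\lambda_\kappa(r)}\le C,
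\end{equation}
and $y_\kappa(r)\le-c$ if $r\ge R_0$. For $r\le r_1$, the first two bounds follow from \eqref{eq:jacobi}, because $g'(y)$ is comparable to $y^{\nu-1}$ on $(0,\kappa_1]$. The remaining ones follow from Lemma \ref{lem:conjugate}, compactness, and the fact that $m_\kappa$ and $Z_\kappa$ are constant for $r\ge R_\kappa$.

Now let $f$ be as in the theorem. Its mass function satisfies $m(r)\le\frac{4\pi}{3}Br^3$ and $|m-m_{\kappa_*}|\le\varepsilon_0$. By \eqref{ineq:cover} and \eqref{ineq:field}, if $\varepsilon_0$ is small, the equation
\begin{equation}\label{eq:kappahat}
m_{\hat\kappa(r)}(r)=m(r)
\end{equation}
has a unique solution $\hat\kappa(r)\in[0,\kappa_1]$ for $r\le r_1$, and a unique solution $\hat\kappa(r)\in[\kappa_-,\kappa_+]$ for $r\ge r_1$. In particular $2m<r$ and $\lambda(r)=\lambda_{\hat\kappa(r)}(r)$.

The function $\hat\kappa$ is continuous on $(0,\infty)$. It vanishes for $r\le r_f:=\sup\{r\ge0:m(r)=0\}$, and it is positive and locally Lipschitz for $r>r_f$. For $r\ge R_0$, equation \eqref{eq:kappahat} reads $M(\hat\kappa(r))=m(r)$. Thus $\hat\kappa(r)$ tends to some $\kappa_f\in[\kappa_-,\kappa_+]$ as $r\to\infty$, and $M(\kappa_f)=\cM(f)$. This $\kappa_f$ is unique because $M'>0$ on $(0,\kappa_c)$. We put
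$$
\hat y(r)=y_{\hat\kappa(r)}(r),\qquad \hat f(x,v)=F_{\hat y(|x|)}(v).
$$
Differentiating \eqref{eq:kappahat}, we obtain
\begin{equation}\label{eq:kappaprime}
Z_{\hat\kappa(r)}(r)\,\hat\kappa'(r)=4\pi r^2\big(\rho(r)-g(\hat y(r))\big)\qquad\text{for a.e. }r>r_f.
\end{equation}

\emph{An exact formula for the deficit.} By \eqref{eq:first}, \eqref{eq:kappaprime} and \eqref{eq:thermo},
$$
\frac{\rm d}{{\rm d}r}N_{\hat\kappa(r)}(r)=4\pi r^2e^\lambda\Big(n(\hat y)+e^{-\hat y}\big(\rho-g(\hat y)\big)\Big)=4\pi r^2e^{\lambda-\hat y}\big(h(\hat y)+\rho\big).
$$
Since $n\le g$, we have $N_{\hat\kappa(r)}(r)\le Cm(r)\to0$ as $r\downarrow r_f$. On the other hand, $N_{\hat\kappa(r)}(r)\to\cN(f_{\kappa_f})$ as $r\to\infty$. For $r\le r_f$ both $f$ and $\hat y$ vanish. Integrating and subtracting $\cN(f)$, we arrive at
\begin{equation}\label{eq:deficit}
\Delta:=\cN(f_{\kappa_f})-\cN(f)=\int_{\R^3}e^{\lambda(|x|)}D\big(f(x,\cdot),\hat y(|x|)\big)\dd x\ge0.
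\end{equation}

\emph{The deficit controls the distance.} We integrate \eqref{ineq:local} over $x$. Recall that $\lambda\ge0$, that $\hat y\le\kappa_1$, and that $\hat y\le-c$ for $r\ge R_0$. Hence there is $\theta_0>0$ such that
\begin{equation}\label{ineq:step1}
\|f-\hat f\|\le C\left(\frac\Delta\theta+\theta\right)\qquad\text{for all }0<\theta\le\theta_0.
\end{equation}
Since $F_y$ is monotone in $y$, we have $\int\jv|F_y-F_{\tilde y}|\dd v=|g(y)-g(\tilde y)|$. The second bound in \eqref{ineq:field} and Fubini's theorem then give
$$
\|\hat f-f_{\kappa_f}\|\le C\int_0^{R_0}r^2|g(\hat\kappa(r))-g(\kappa_f)|\dd r\le C\int_{r_f}^\infty\min\{s,R_0\}^3g'(\hat\kappa(s))|\hat\kappa'(s)|\dd s.
$$
By \eqref{eq:kappaprime} and the first bound in \eqref{ineq:field}, the right side is at most
$$
C\int_0^\infty s^2|\rho-g(\hat y)|\dd s\le C\|f-\hat f\|.
$$
Together with \eqref{ineq:step1}, this shows that $X:=\|f-f_{\kappa_f}\|$ satisfies $X\le C(\Delta/\theta+\theta)$ for $0<\theta\le\theta_0$. Since $X\le2M(\kappa_+)$, we may take $\theta$ to be a small fixed multiple of $X$ when $X>0$. This yields $X^2\le C\Delta$, which is \eqref{ineq:main}.
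\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:min} (ii)]
This is Jacobi's argument. We drop the index $\kappa_*$. Since $Z>0$ near $0$ and $Z(R)<0$, there is $r_0\in(0,R)$ with $Z(r_0)=0$. As in Lemma \ref{lem:conjugate}, $Z'(r_0)\ne0$.

Fix $r_2\in(r_0,R)$, and consider Lipschitz functions $\xi$ with $\xi(0)=0$, $|\xi'|\le Cr^2$ and $\xi=0$ on $[r_2,\infty)$. For small $\varepsilon$, let $f^\varepsilon=F_{y^\varepsilon(|x|)}$, where $g(y^\varepsilon)=g(y)+\varepsilon\xi'/(4\pi r^2)$ on $(0,r_2)$ and $y^\varepsilon=y$ elsewhere. Its mass function is $m+\varepsilon\xi$, so $\cM(f^\varepsilon)=M(\kappa_*)$. Up to a constant, $\cN(f^\varepsilon)$ is the integral over $(0,r_2)$ of the $C^2$ Lagrangian
$$
\cL(r,m,m')=4\pi r^2\left(1-\frac{2m}{r}\right)^{-\frac12}(n\circ g^{-1})\left(\frac{m'}{4\pi r^2}\right),
$$
evaluated along $m+\varepsilon\xi$. We have $\cL_{m'}=e^{\lambda-y}$ and $\cL_{m'm'}<0$, and \eqref{eq:EL} is the Euler--Lagrange equation. Thus the first variation vanishes and $Z$ solves the Jacobi equation.

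Let $Q$ be the bilinear form of the second variation and $\xi_0=Z\mathbf 1_{[0,r_0]}$. Integration by parts gives
$$
Q(\xi_0,\xi)=\cL_{m'm'}Z'(r_0)\,\xi(r_0),
$$
with no boundary term at $0$ since $\xi=O(r^3)$. Hence $Q(\xi_0,\xi_0)=0$, while $Q(\xi_0,\cdot)$ is not identically zero. It follows that $Q(\xi,\xi)>0$ for some $\xi$. For this $\xi$ we have $\cN(f^\varepsilon)>\cN(f_{\kappa_*})$ for all small $\varepsilon\neq0$.
\end{proof}

\section{Global existence and nonlinear stability}\label{sec:stability}

We write $\gamma=e^{\mu-\lambda}$. When parametrized by $t$, the future directed geodesics of rest mass $m_0\in\{0,1\}$ solve
\begin{equation}\label{eq:char}
\frac{{\rm d}x}{{\rm d}t}=\gamma\frac vE,\qquad \frac{{\rm d}v}{{\rm d}t}=-\big(\dot\lambda w+\gamma\mu'E\big)\frac xr,\qquad E=\sqrt{m_0^2+|v|^2},
\end{equation}
and their affine parameter is $\int e^\mu E^{-1}\dd t$. For $m_0=1$ these are the characteristics of \eqref{eq:vlasov}. The angular momentum $\ell=|x\times v|$ is constant, and
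\begin{equation}\label{eq:rw}
\frac{{\rm d}r}{{\rm d}t}=\gamma\frac wE,\qquad \frac{{\rm d}w}{{\rm d}t}=-\dot\lambda w-\gamma\mu'E+\frac{\gamma\ell^2}{r^3E}.
\end{equation}
From \eqref{eq:field} we also have
\begin{equation}\label{eq:mulambda}
\lambda'=e^{2\lambda}\left(4\pi r\rho-\frac m{r^2}\right),\qquad \mu+\lambda=-4\pi\int_r^\infty se^{2\lambda}(\rho+p)\dd s\le0.
\end{equation}

\begin{lemma}[Balance laws]\label{lem:balance}
Along a regular solution, $\cM(f(t))$ and $\cN(f(t))$ are constant. Moreover, the functions
$$
a=4\pi re^{2\lambda}j,\qquad b=4\pi re^{\mu+\lambda}p
$$
satisfy, for $r>0$,
\begin{equation}\label{eq:balance}
\partial_ta+\partial_rb=S:=4\pi e^{\mu+\lambda}\left(p_\perp-p-e^{2\lambda}\frac mr(\rho+p)\right),
\end{equation}
where $p_\perp=\int(|v|^2-w^2)\jv^{-1}f\dd v$.
\end{lemma}

\begin{proof}
By \eqref{eq:lambdadot}, $\dot m=-4\pi r^2\gamma j$, which vanishes for large $r$. Hence $\cM$ is conserved. The divergence of the vector field in \eqref{eq:char} is $-(\dot\lambda+\gamma\lambda'w/E)$, so the flow preserves the measure $e^\lambda\dd x\dd v$. Hence $\cN$ is conserved, and \eqref{eq:vlasov} is a continuity equation for $e^\lambda f$. Multiplying this equation by $w$, integrating over $v$ and using \eqref{eq:rw}, we get
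$$
\partial_t(e^\lambda j)+\frac1{r^2}\partial_r(r^2e^\mu p)=-e^\lambda\dot\lambda j-e^\mu\mu'\rho+\frac{e^\mu p_\perp}{r}.
$$
This can be rewritten as
$$
\partial_t(re^{2\lambda}j)+\partial_r(re^{\mu+\lambda}p)=e^{\mu+\lambda}\big(p_\perp-p+r\lambda'p-r\mu'\rho\big).
$$
By \eqref{eq:field} and \eqref{eq:mulambda}, $r\lambda'p-r\mu'\rho=-e^{2\lambda}(\rho+p)m/r$.
\end{proof}

The next lemma applies to regular solutions of any size. Its constant depends neither on the length of the time interval nor on any pointwise bound for the matter.

\begin{lemma}[Uniform momentum bound]\label{lem:momentum}
For every $A\ge1$ there is $C_A\ge1$ with the following property. Suppose that a regular solution satisfies
\begin{equation}\label{cond:A}
\int_0^\infty(1+r^2)\rho(t,r)\dd r\le A,\qquad \sup_{r>0}e^{\lambda(t,r)}\le A
\end{equation}
for all $t\in[0,T]$. Then along every solution of \eqref{eq:char},
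\begin{equation}\label{ineq:momentum}
E(t)\le C_A\big(E(0)+1+\ell\big)\qquad\text{for all }t\in[0,T].
\end{equation}
\end{lemma}

\begin{proof}
All constants depend only on $A$. By continuous dependence on the initial point we may assume $\ell>0$, so that the geodesic avoids $r=0$. We have $|j|\le\rho$ and $p+p_\perp\le\rho$. Therefore \eqref{cond:A} and \eqref{eq:mulambda} imply, for some $\gamma_0>0$,
\begin{equation}\label{ineq:basic}
\gamma_0\le\gamma\le1,\qquad |a|\le Cr\rho,\qquad |S|\le C\rho,\qquad \frac m{r^2}\le\frac{C}{1+r^2}.
\end{equation}

\emph{A corrected rapidity.} Define $E_\perp$, $\psi$ and $\vartheta$ along the geodesic by
$$
E_\perp^2=m_0^2+\frac{\ell^2}{r^2},\qquad w=E_\perp\sinh\psi,\qquad E=E_\perp\cosh\psi,\qquad \vartheta=\frac{\ell^2}{r^2E_\perp^2}\in(0,1].
$$
From \eqref{eq:rw} we obtain
\begin{equation}\label{eq:Eperp}
\frac{{\rm d}r}{{\rm d}t}=\gamma\tanh\psi,\qquad \frac{\rm d}{{\rm d}t}\log E_\perp=-\frac{\gamma\vartheta}{r}\tanh\psi,
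\end{equation}
and then ${\rm d}\psi/{\rm d}t=-\dot\lambda\tanh\psi-\gamma\mu'+\gamma\vartheta/r$. By \eqref{eq:field} and \eqref{eq:lambdadot} we have $\dot\lambda=-\gamma a$ and $\gamma\mu'=b+e^{\mu+\lambda}m/r^2$. Thus
\begin{equation}\label{eq:psi}
\frac{{\rm d}\psi}{{\rm d}t}=a\frac{{\rm d}r}{{\rm d}t}-b-e^{\mu+\lambda}\frac m{r^2}+\frac{\gamma\vartheta}{r}.
\end{equation}
The first two terms are not controlled pointwise by \eqref{cond:A}. By \eqref{eq:balance}, however, they are a total derivative up to integrals of the matter. Let $\zeta(r)=r^2/(1+r^2)$ and
$$
J(t,r)=(1-\zeta(r))\int_0^ra(t,s)\dd s-\zeta(r)\int_r^\infty a(t,s)\dd s.
$$
Since $b$ vanishes at $r=0$ and for large $r$, Lemma \ref{lem:balance} gives
$$
\partial_rJ=a-\zeta'\int_0^\infty a\dd s,\qquad \partial_tJ=-b+(1-\zeta)\int_0^rS\dd s-\zeta\int_r^\infty S\dd s.
$$
Therefore $\chi(t):=\psi(t)-J(t,r(t))$ satisfies
\begin{equation}\label{eq:chi}
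\frac{{\rm d}\chi}{{\rm d}t}=\frac{\gamma\vartheta}{r}-W,
\end{equation}
where
$$
W=e^{\mu+\lambda}\frac m{r^2}+(1-\zeta)\int_0^rS\dd s-\zeta\int_r^\infty S\dd s-\zeta'\frac{{\rm d}r}{{\rm d}t}\int_0^\infty a\dd s.
$$
By \eqref{cond:A} we have $\int_0^rs\rho\dd s\le Ar$, $\int_r^\infty s\rho\dd s\le A/r$ and $\int_r^\infty\rho\dd s\le A/(1+r^2)$. With \eqref{ineq:basic}, these bounds yield
\begin{equation}\label{ineq:JW}
|J|\le\frac{Cr}{1+r^2},\qquad |W|\le\frac{C}{1+r^2}.
\end{equation}

\emph{Growth of the energy.} Let $\tilde E=E_\perp\cosh\chi$. As $J$ is bounded, $C^{-1}E\le\tilde E\le CE$ and
\begin{equation}\label{ineq:tanh}
|\tanh\psi-\tanh\chi|\le\frac{C|J|}{\cosh^2\chi}.
\end{equation}
By \eqref{eq:Eperp} and \eqref{eq:chi},
$$
\frac{\rm d}{{\rm d}t}\log\tilde E=\frac{\gamma\vartheta}{r}(\tanh\chi-\tanh\psi)-W\tanh\chi.
$$
Hence \eqref{ineq:JW} and \eqref{ineq:tanh} give
\begin{equation}\label{ineq:gain}
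\left|\frac{\rm d}{{\rm d}t}\log\tilde E\right|\le\frac{C}{1+r^2}.
\end{equation}

\emph{Energetic particles cross only once.} Let $V=r\tanh\chi$. Using \eqref{eq:Eperp}, \eqref{eq:chi}, the identity $\vartheta=1-m_0^2/E_\perp^2$ and $\cosh\chi=\tilde E/E_\perp$, we compute
\begin{align*}
\frac{{\rm d}V}{{\rm d}t}&=\gamma\tanh\psi\tanh\chi+\frac{\gamma\vartheta-rW}{\cosh^2\chi}\\
&=\gamma+\gamma\tanh\chi\,(\tanh\psi-\tanh\chi)-\frac{\gamma m_0^2}{\tilde E^2}-\frac{rW}{\cosh^2\chi}.
\end{align*}
Since $rE_\perp\le r+\ell$, we have
$$
\frac{r}{(1+r^2)\cosh^2\chi}\le\frac{rE_\perp}{(1+r^2)\tilde E}\le\frac{1+\ell}{\tilde E}.
$$
Together with \eqref{ineq:JW} and \eqref{ineq:tanh}, this gives
$$
\frac{{\rm d}V}{{\rm d}t}\ge\gamma_0-\frac1{\tilde E^2}-C\,\frac{1+\ell}{\tilde E}.
$$
So there is $\Lambda\geq1$ such that ${\rm d}V/{\rm d}t\ge\gamma_0/2$ whenever $\tilde E\ge\Lambda(1+\ell)$.

Suppose now that $\tilde E(t_1)>\Lambda(1+\ell)$, and let $t_0\ge0$ be the smallest time such that $\tilde E\ge\Lambda(1+\ell)$ on $[t_0,t_1]$. Then $\tilde E(t_0)\le\max\{\tilde E(0),\Lambda(1+\ell)\}$. Since $|V|\le r$,
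$$
\int_{t_0}^{t_1}\frac{{\rm d}t}{1+r^2}\le\frac2{\gamma_0}\int_\R\frac{{\rm d}V}{1+V^2}=\frac{2\pi}{\gamma_0}.
$$
By \eqref{ineq:gain}, $\tilde E(t_1)\le C\tilde E(t_0)$. This proves \eqref{ineq:momentum}.
\end{proof}

We can now combine the two parts of the argument. The momentum bound supplies the density bound needed in Theorem \ref{thm:min}, and Theorem \ref{thm:min} returns the hypothesis \eqref{cond:A}.

\begin{proof}[Proof of Theorem \ref{thm:stability}]
The equations are invariant under $(t,v)\mapsto(-t,-v)$ and $f_{\kappa_*}$ is even in $v$, so it suffices to consider $t\ge0$. A subscript $*$ refers to the star $f_*=f_{\kappa_*}$.

\emph{Choice of constants.} We define, in this order,
\begin{gather*}
A=2+\max\left\{\int_0^\infty(1+r^2)\rho_*\dd r,\ \sup e^{\lambda_*}\right\},\\
P=C_A(2+K+K^2),\qquad B=\max\left\{\frac{4\pi}{3}KP^4,\ \sup\rho_*\right\}.
\end{gather*}
Let $\varepsilon_0$ be given by Theorem \ref{thm:min} (i) for this $B$. From now on, $C$ depends only on $\Phi$, $\kappa_*$ and $K$.

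Consider a spherically symmetric $f\ge0$ with $\rho\le B$ and $\varepsilon:=\|f-f_*\|\le1$. The function $\sigma(r)=\int\jv|f-f_*|\dd v$ satisfies $\sigma\le2B$ and $4\pi\int_0^\infty r^2\sigma\dd r=\varepsilon$. Splitting the integrals at $r=\varepsilon^{1/3}$, we get
$$
\int_0^\infty\sigma\dd r\le C\varepsilon^{\frac13},\qquad \int_0^\infty r\sigma\dd r\le C\varepsilon^{\frac23}.
$$
Both $|\rho-\rho_*|$ and $|p-p_*|$ are bounded by $\sigma$, and $|m-m_*|/r\le4\pi\int_0^\infty s\sigma\dd s$. In view of \eqref{eq:field} and \eqref{eq:mulambda}, there is therefore $\varepsilon_1\in(0,\min\{1,\varepsilon_0\}]$ such that, if $\varepsilon\le\varepsilon_1$, then $2m<r$, the bounds \eqref{cond:A} hold with $A-1$ in place of $A$, and
\begin{equation}\label{ineq:metric}
\|\lambda-\lambda_*\|_{L^\infty}+\|\mu-\mu_*\|_{L^\infty}\le C\varepsilon^{\frac23}.
\end{equation}

\emph{The initial deficit.} The datum $\mathring f$ has $\rho\le B$. If $\delta_0\le\varepsilon_1/2$, the preceding paragraph applies to it, and in particular it launches a regular solution. Let $\bar\kappa=\kappa_{\mathring f}$. Since $|M(\bar\kappa)-M(\kappa_*)|\le\delta$ and $M'(\kappa_*)>0$, we have $|\bar\kappa-\kappa_*|\le C\delta$ for small $\delta_0$. The $C^1$ dependence on $\kappa$ then gives
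$$
\|f_{\bar\kappa}-f_*\|+|\cN(f_{\bar\kappa})-\cN(f_*)|\le C\delta.
$$
Moreover, $G$ is $1$-Lipschitz and $|e^\lambda-e^{\lambda_*}|\le C|m-m_*|/r\le C\delta/r$ at $t=0$. Hence
$$
|\cN(\mathring f)-\cN(f_*)|\le A\delta+C\delta\int_{\R^3}\frac{\rho_*(|x|)}{|x|}\dd x\le C\delta,
$$
and we conclude that
\begin{equation}\label{ineq:initial}
\cN(f_{\bar\kappa})-\cN(\mathring f)\le C\delta.
\end{equation}

\emph{The continuity argument.} Let $T^*$ be the supremum of the times $T<T_{\max}$ such that \eqref{cond:A} and $\|f(t)-f_*\|\le\varepsilon_1$ hold on $[0,T]$. The three quantities involved are continuous in $t$, and the inequalities are strict at $t=0$. Thus $T^*>0$.

On the support of $\mathring f$ we have $\jv\le1+K$ and $\ell\le K^2$. By Lemma \ref{lem:momentum}, $\jv\le P$ on the support of $f(t)$ for $t<T^*$. Since $f\le K$, this implies $\rho(t)\le B$. Hence Theorem \ref{thm:min} (i) applies to $f(t)$, and $\kappa_{f(t)}=\bar\kappa$ by conservation of $\cM$. Conservation of $\cN$, \eqref{ineq:main} and \eqref{ineq:initial} give
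\begin{equation}\label{ineq:final}
\|f(t)-f_*\|\le\|f(t)-f_{\bar\kappa}\|+C\delta\le C\delta^{\frac12}\qquad\text{for }t<T^*.
\end{equation}
We choose $\delta_0$ so small that the right side is at most $\varepsilon_1/2$. Then on $[0,T^*)$ the bounds \eqref{cond:A} hold with $A-1$, and $\|f(t)-f_*\|\le\varepsilon_1/2$. By continuity, $T^*=T_{\max}$.

Consequently $|v|\le P$ on the support of $f$ over $[0,T_{\max})$, and the continuation criterion gives $T_{\max}=\infty$. This proves (i). Part (ii) follows from \eqref{ineq:final} and \eqref{ineq:metric}.

\emph{Completeness.} The bounds \eqref{cond:A} now hold for all $t\ge0$. On bounded time intervals, $\dot\lambda$ and $\mu'$ are bounded, so $|x|$ and $|\log E|$ are bounded along any solution of \eqref{eq:char}. Hence every timelike or null geodesic exists for all $t\ge0$. By Lemma \ref{lem:momentum}, its energy $E$ is bounded on $[0,\infty)$. Since $\mu$ is bounded, its affine length $\int_0^\infty e^\mu E^{-1}\dd t$ is infinite. Finally, outgoing radial light rays satisfy ${\rm d}r/{\rm d}t=\gamma\ge\gamma_0$, so they reach $r=\infty$. This proves (iii).
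\end{proof}

\end{document}
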